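# Vojta's conjecture for blow-ups of abelian varieties, and integral points on torus bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the gcd inequality predicted by Vojta and Silverman for all abelian and semiabelian varieties over number fields, and more generally for all torus bundles over abelian varieties. Vojta's main conjecture follows for every smooth projective variety birational to an abelian variety. We also extend the Faltings–Vojta theorem on integral points to these bundles, which include the fibres of mixed Shimura varieties.

## 1. Results

### Previous work

Bugeaud, Corvaja and Zannier [BCZ] proved that $\log\gcd(a^n-1,b^n-1)=o(n)$ for multiplicatively independent integers $a,b$. Corvaja and Zannier [CZ] extended this to $S$-units, and Levin [Le] to subschemes of codimension at least two in any torus.

Silverman [Si] deduced the analogous bounds for abelian varieties and for $E\times\mathbb G_m$ from Vojta's conjecture [V1, Conj. 3.4.3]. Unconditionally, McKinnon [Mc] treated blow-ups of $E\times E$ with $E$ of rank one. General bounds such as that of García-Fritz and Pasten [GP] have a fixed constant in place of $\varepsilon$. Analogues are known for holomorphic curves [Ya] and over function fields [FF]. Over number fields, the gcd bound for abelian surfaces and Corollary D(iv) below are still presented as conditional in [RV, §3].

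For integral points, the Zariski closure is known in abelian varieties by Faltings [F1, F2] and in semiabelian varieties by Vojta [V2].

### Definitions

A *torus bundle* is a torsor $\pi:G\to A$ under $T=\mathbb G_m^k$ over an abelian variety $A/\overline{\mathbb Q}$. Thus $G=L_1^\times\times_A\cdots\times_A L_k^\times$ for arbitrary line bundles $L_j$. Let $\chi_j$ be the tautological section of $\pi^*L_j$. Semiabelian varieties are the case $L_j\in\operatorname{Pic}^0(A)$.

A *toric compactification* is $\bar G=\bar T\times^TG$, with $\bar T$ a smooth projective toric variety. The orbits of $\bar T$ divide $\bar G$ into *strata*.

For closed irreducible $Z\subset G$, let $T_Z$ be its stabiliser in $T$. Call $Z$ a *coset* if $\pi$ maps $Z/T_Z$ isomorphically onto a translate of an abelian subvariety.

Sums $\sum_w$ over places carry the usual weights that make them independent of the number field. Fix adelic metrics on the $L_j$ and put $\lambda_{j,w}(x)=-\log\|\chi_j(x)\|_w$. A set $\Lambda\subset G(\overline{\mathbb Q})$ has *finite rank* if:

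1. $\pi(\Lambda)$ lies in a subgroup of finite rank;
2. there are a number field $K$, a finite set $S$ of its places and a constant $c$ such that, for each $x\in\Lambda$ and each $j$, some $r_j(x)\in\mathbb R^S$ (extended by zero) satisfies $\sum_w|\lambda_{j,w}(x)-r_j(x)_{w|K}|\le c$.

The $\mathcal O_{K,S}$-points of a model of $G$ have finite rank, by the Mordell–Weil theorem. So does a finite rank subgroup of a semiabelian variety, because the $\lambda_{j,w}$ are homomorphisms for the canonical metrics.

For a closed subscheme $Y\subset\bar G$, let $h_Y$ be the height attached to the exceptional divisor of the blow-up along $Y$. This is Silverman's generalised logarithmic gcd. Let $h\ge0$ be an ample height on $\bar G$.

### New results

**Theorem A.** *Let $Y\subset\bar G$ meet every stratum $\Sigma$ in codimension at least two in $\Sigma$. Let $\Lambda$ have finite rank and let $\varepsilon>0$. Then*
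$$h_Y(x)\le\varepsilon h(x)+O(1)$$
*for all $x\in\Lambda$ outside a proper Zariski closed subset of $G$.*

For $G=A$ the hypothesis is just $\operatorname{codim}Y\ge2$. In general, by Lemma 1, it holds in a suitable $\bar G$ for the closure of any closed subscheme of $G$ of codimension at least two.

**Theorem B.** *The Zariski closure of any set of $\mathcal O_{K,S}$-points of a torus bundle is a finite union of cosets.*

**Corollary C (Vojta's conjecture).** *Let $X$ be a smooth projective variety over a number field $K$, geometrically birational to an abelian variety. Let $D$ be an effective divisor, $S$ a finite set of places, $h$ an ample height and $\varepsilon>0$. Then, on $X(K)$ outside a proper closed subset,*
$$\sum_{v\in S}\lambda_{D,v}(x)+h_{K_X}(x)\le\varepsilon h(x)+O(1).$$

For a nonzero rational point $P$ on an elliptic curve with integral Weierstrass equation, let $\operatorname{den}(P)^2$ be the denominator of $x(P)$.

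**Corollary D.** *Let $E_1,E_2$ be elliptic curves over $\mathbb Q$ and let $\varepsilon>0$.*

*(i) Outside a proper closed subset of $E_1\times E_2$, all rational pairs satisfy $\log\gcd(\operatorname{den}P,\operatorname{den}Q)\le\varepsilon(h(P)+h(Q))+O(1)$.*

*(ii) If $(P,Q)$ generates a Zariski dense subgroup, then $\log\gcd(\operatorname{den}(mP),\operatorname{den}(nQ))\le\varepsilon(m^2+n^2)+O(1)$ for all $m,n\ge1$.*

*(iii) If $P$ has infinite order and $a\ge2$ is an integer, then $\log\gcd(\operatorname{den}(mP),a^n-1)\le\varepsilon(m^2+n)+O(1)$ for all $m,n\geq1$.*

*(iv) All but finitely many pairs with $\operatorname{den}P=\operatorname{den}Q$ lie on the graph of a $\mathbb Q$-isomorphism of elliptic curves $E_1\to E_2$.*

The results are ineffective, and the exceptional set in Corollary C may depend on $K$ and $S$.

### Method

A torus bundle has no group law in general. In his work on mixed Shimura varieties, Chen [Ch, §§2, 4] handles such bundles through two structures that remain. One is the weight homothety, which acts by $a$ on the abelian part and by $a^2$ on the toric part. The other is the real Heisenberg structure.

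We study the same bundles by the Diophantine method of Vojta and Faltings, and similar structures appear. The homothety computes the intersection numbers (§2), and the Heisenberg frame shows when they are positive (§4).

The gcd bound then comes from a count on $G^m$. Vanishing to relative order $\ell$ along all $m$ pull-backs of $Y$ uses up only a proportion $O(\ell^2/m)$ of the sections of a Vojta divisor (§5). So $\ell$ can be taken arbitrarily large.

### Tools

Besides standard properties of heights [BG], we use the following.

**Siu's inequality** [La, Thm. 2.2.15]. For nef $P,P'$ on a projective variety of dimension $M$, $\operatorname{vol}(P-P')\ge P^M-MP^{M-1}P'$.

**Siegel's lemma** (Bombieri–Vaaler, [BG, §2.9]). A nonzero subspace $\mathcal E\subset K^u$ contains a nonzero vector of height at most $h(\mathcal E)/\dim\mathcal E+c(K)$. Here $h(\mathcal E)$ is at most the sum of the Euclidean heights of any basis of its equations over $\overline{\mathbb Q}$.

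**Product theorem** ([F1, §3], [Ev]). Given $m\ge2$, $n\ge1$ and $\delta>0$, there is $c_1$ with the following property. Let $\Theta\ne0$ be a polynomial over $\overline{\mathbb Q}$ in $m$ blocks of $n$ variables, of degree at most $e_i$ in block $i$, where $e_i/e_{i+1}\ge c_1$. Suppose its Taylor coefficients at $(y_1,\dots,y_m)$ vanish whenever $\sum|\alpha_i|/e_i\le\delta$. Then some $y_i$ is a zero of a nonzero polynomial $g$ with
$$\deg g\le c_1,\qquad e_ih(g)\le c_1\big(h(\Theta)+e_1+\dots+e_m\big).$$
The sources give a proper product subvariety with such bounds. One obtains $g$ from the Chow form of a proper factor.

## 2. The weight homothety

In this section the ground field is any algebraically closed field of characteristic zero.

Say that a closed $V\subset\bar G$ has *toric dimension at most $s$* if $\dim(V\cap\Sigma)\le s-\operatorname{codim}\Sigma$ for every stratum $\Sigma$ that it meets. This property passes to preimages under a refinement $\bar G'\to\bar G$, since each stratum maps onto a stratum with equidimensional fibres. An irreducible closed $Z\subset G$ is *well placed* in $\bar G$ if its closure has toric dimension at most $\dim Z$.

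**Lemma 1.** *Every $Z$ is well placed in some refinement of $\bar G$.*

*Proof* (after Tevelev [Te]). Refine $\bar T$ to $\bar T'$ so that the orbit map $t\mapsto t^{-1}\bar Z$ to the Hilbert scheme of $\bar G$ extends to $\bar T'$. The resulting flat family meets $\bar T'\times G$ in the closure of $\{(t,g):tg\in Z\}$. This is the preimage of the closure of $Z$ under the $T$-torsor $\bar T'\times G\to\bar G'$. Over an orbit of codimension $c$ it has dimension at most $k-c+\dim Z$. Subtract $k$. ∎

Fix a very ample $H$ on $\bar G$ and a very ample symmetric $L_0$ on $A$. Let $D_j=\operatorname{div}\chi_j$ on $\bar G$.

Let $m\ge2$, let $\mathbf a=(a_1,\dots,a_m)$ be positive integers, and put $d_i=a_i^2$. Write $\pi_i,H_i,D_{j,i}$ for pull-backs from the $i$-th factor of $\bar G^m$. Choose a refinement $W_{\mathbf a}$ of $\bar G^m$ on which each divisor $D=d_iD_{j,i}-d_{i+1}D_{j,i+1}$ has disjoint positive and negative parts $D^\pm$. Put $|D|=D^++D^-$ and
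$$\Omega_{\mathbf a}=\sum_{i<m}(a_i\pi_i-a_{i+1}\pi_{i+1})^*L_0,\qquad
\Delta_{\mathbf a}=\sum_{i<m}\sum_j|d_iD_{j,i}-d_{i+1}D_{j,i+1}|,\qquad
H_{\mathbf a}=\sum_i d_iH_i .$$
These classes are compatible with further refinement.

**Lemma 2.** *For each $\epsilon>0$ there is $C_0$ such that $\Delta_{\mathbf a}+C\Omega_{\mathbf a}+\epsilon H_{\mathbf a}$ is nef for all $C\ge C_0$ and all $\mathbf a$.*

*Proof.* We have $|D|=2D^+-D=2D^-+D$, and no curve $\Gamma$ lies in both $D^+$ and $D^-$. Hence $|D|\cdot\Gamma\ge-|D\cdot\Gamma|$.

Also $D\sim d_i\pi_i^*L_j-d_{i+1}\pi_{i+1}^*L_j$. For every $\epsilon'>0$, the hermitian form $\mathcal H_j$ of $L_j$ satisfies
$$|\mathcal H_j(v,v)-\mathcal H_j(v',v')|\le|\mathcal H_j(v-v',v+v')|\le C(\epsilon')|v-v'|^2+\epsilon'(|v|^2+|v'|^2),$$
where the norm is that of $L_0$. Take $v=a_iv_i$ and $v'=a_{i+1}v_{i+1}$. It follows that $C(\epsilon')\Omega_{\mathbf a}+\epsilon'\sum d_i\pi_i^*L_0\pm D$ is nef. Finally, a multiple of $H$ minus $\pi^*L_0$ is nef. ∎

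For irreducible closed $Z_1,\dots,Z_m\subset G$ of dimension $n$, let $X_{\mathbf a}(Z_1,\dots,Z_m)$ be the closure of their product in $W_{\mathbf a}$. Put $M=mn$.

**Lemma 3.** *Suppose the $Z_i$ are well placed in a refinement $\bar G'$. Every intersection number of $\Omega_{\mathbf a},\Delta_{\mathbf a},d_1H_1,\dots,d_mH_m$ on $X_{\mathbf a}$ equals $\prod d_i^n$ times its value for $\mathbf a=\mathbf 1$. That value depends only on the numerical classes of the closures $\bar Z_i\subset\bar G'$.*

*Proof.* Write $L_j=L_j^+\otimes p_j$ with $L_j^+$ symmetric and $p_j\in A^\vee$. Replacing each $p_j$ by a Poincaré bundle, we realise $G$ as the restriction of a torus bundle on $A\times(A^\vee)^k$ whose line bundles are symmetric. The class $H$ extends, since $\operatorname{Pic}\bar G$ is generated by $\operatorname{Pic}A$ and boundary divisors. So we may assume that all $L_j$ are symmetric.

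Isomorphisms $[a]^*L_j\cong L_j^{a^2}$ then define the *weight homothety* $[a]:G\to G$. It covers multiplication by $a$ and satisfies $[a](tx)=t^{a^2}[a]x$. It extends to a finite endomorphism of $\bar G'$ preserving each stratum.

By Leray–Hirsch, the cohomology of $\bar G'$ is generated by $H^1(A)$ and the boundary divisors. So $[a]^*=a^r$ on $H^r$, and $[a_i]_*[\bar Z_i]=d_i^n[\bar Z_i]$.

Refine so that there are morphisms $\beta:W_{\mathbf 1}\to\bar G'^m$ and $\phi:W_{\mathbf a}\to W_{\mathbf 1}$, the latter extending $([a_1],\dots,[a_m])$. Numerically, the classes for $\mathbf a$ are the pull-backs under $\phi$ of those for $\mathbf 1$.

If $V\subset G^m$ is well placed, the boundary part of $\beta^{-1}(\bar V)$ has dimension less than $\dim V$. So $\beta^*[\bar V]$ is the class of the strict transform. Apply this to $\prod Z_i$ and to $\prod[a_i]Z_i$:
$$\phi_*[X_{\mathbf a}]=\beta^*\prod_i[a_i]_*[\bar Z_i]=\prod_i d_i^n\cdot\beta^*\prod_i[\bar Z_i]=\prod_i d_i^n\cdot[X_{\mathbf 1}].$$
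The projection formula finishes the proof. ∎

## 3. From volumes to heights

Fix a nonprincipal ultrafilter on the indices $\nu\in\mathbb N$. Limits and "almost all" refer to it. Let $(x_\nu)$ lie in a set of finite rank, and let $\theta_\nu\to\infty$ satisfy $h(x_\nu)=O(\theta_\nu)$. In the ultrapower of $\overline{\mathbb Q}$, put
$$F=\{(c_\nu):\lim h(c_\nu)/\theta_\nu=0\}.$$
This is an algebraically closed field of cardinality continuum.

The sequence defines a point $x$ of $G$ over the ultrapower. Its *small locus* $Z$ is the smallest closed subvariety of $G_F$ containing $x$. It is irreducible. Its dimension $n$ is zero exactly when $\lim h(x_\nu)/\theta_\nu=0$.

Specialising the equations of $Z$ gives irreducible $n$-dimensional varieties $Z_\nu\ni x_\nu$ for almost all $\nu$. By Lemma 1 and spreading out, $Z$ and almost all $Z_\nu$ are well placed in one compactification, and their closures belong to one flat family over an irreducible base. Lemma 3 therefore gives:

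> **(H)** For all $\nu_1,\dots,\nu_m$ in a suitable set of the ultrafilter, and all $\mathbf a$, the intersection numbers on $X_{\mathbf a}(Z_{\nu_1},\dots,Z_{\nu_m})$ are $\prod d_i^n$ times those on $X_{\mathbf 1}(Z,\dots,Z)$.

The next result is a version of the Vojta–Faltings method. Unlike the inequalities of Rémond [Ré] and Dill [Di], it does not require a nef divisor.

**Proposition 4.** *Assume $n\ge1$. Let $p^+,p^-$ be rational maps from $G$ to projective spaces, defined over $\overline{\mathbb Q}$ and regular at $x$. Fix $m\ge2$ and positive integers $R,C$. On a modification of $X_{\mathbf a}(Z_{\nu_1},\dots,Z_{\nu_m})$ resolving these maps, put*
$$\mathcal N=R\Delta_{\mathbf a}+C\Omega_{\mathbf a}+\sum_i d_i\operatorname{pr}_i^*\big((p^+)^*\mathcal O(1)-(p^-)^*\mathcal O(1)\big).$$
*Suppose there is $\kappa>0$ such that $\operatorname{vol}\mathcal N\ge\kappa\prod d_i^n$ for all $\mathbf a$ and all $\nu_1,\dots,\nu_m$ in some set of the ultrafilter. Then*
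$$\mu:=\lim\frac{h(p^+(x_\nu))-h(p^-(x_\nu))}{\theta_\nu}\ge0.$$

*Proof.* Implied constants are independent of $\mathbf a$, the $\nu_i$, and the parameters $\delta,\eta,U,N$ introduced below.

**Step 1: presenting $\mathcal N$.** Taking the Segre product of both $p^\pm$ with an embedding of $\bar G$, we may assume that $p^+$ is birational onto its image on $Z$.

Choose a very ample divisor $H'$ avoiding $x$, with all $H'\pm D_j$ very ample. Choose bases $u_j^\pm$ of the spaces of rational functions $H^0(\mathcal O(H'\pm D_j))$. Represent $p^\pm$, the embedding by $H'$, and the map given by $\pi^*L_0$ by tuples of rational functions. After linear changes of coordinates, all these functions are regular and nonzero at $x$. Call this finite set of functions $\mathcal F$.

For $z=(z_1,\dots,z_m)$, let $\sigma(z)$ be the Segre product of the following tuples:

- for each $i$, all monomials of degree $d_i$ in $p^+(z_i)$;
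- for each $i<m$, taken $C$ times, the $2d_i$-th powers of the coordinates of $\pi z_i$, and likewise for $i+1$;
- for each $i<m$ and each $j$, taken $R$ times, the tuple of all products $u(z_i)^{d_i}u'(z_{i+1})^{d_{i+1}}$ with $(u,u')$ in $u_j^+\times u_j^-$ or in $u_j^-\times u_j^+$.

The last tuple generates $\mathcal O(d_iH_i'+d_{i+1}H'_{i+1}+|d_iD_{j,i}-d_{i+1}D_{j,i+1}|)$. Let $\tau(z)$ be the Segre product of:

- for each $i$, the $d_i$-th powers of the coordinates of $p^-(z_i)$;
- for each $i<m$, taken $C$ times, the coordinates of $a_i\pi z_i+a_{i+1}\pi z_{i+1}$;
- for each $i<m$, taken $Rk$ times, the $d_i$-th powers of the $H'$-coordinates of $z_i$, and likewise for $i+1$.

The parallelogram law gives $\mathcal N=\sigma^*\mathcal O(1)-\tau^*\mathcal O(1)$. The map $\tau$ has $O(1)$ coordinates $\tau_r$. Each coordinate of $\sigma$ is a monomial of degree $O(d_i)$ in the $f(z_i)$, $f\in\mathcal F$.

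Up to errors with bounded sum over $w$, we have $\log\max|u_j^\pm|_w=\lambda_{H',w}\pm\lambda_{j,w}$. Hence
$$\begin{aligned}h(\sigma(z))-h(\tau(z))={}&R\sum_{i,j}\sum_w|d_i\lambda_{j,w}(z_i)-d_{i+1}\lambda_{j,w}(z_{i+1})|+C\sum_i\hat h_{L_0}(a_i\pi z_i-a_{i+1}\pi z_{i+1})\\&+\sum_i d_i\big(h(p^+(z_i))-h(p^-(z_i))\big)+O\Big(\sum d_i\Big).\end{aligned}\tag{1}$$

**Step 2: choosing the points.** Choose a transcendence basis $t=(t_1,\dots,t_n)$ of $F(Z)$ inside $\mathcal F$. For $f\in\mathcal F$, let $\Pi_f(t,f)=0$ be its irreducible equation over $F$, normalised to have a coefficient $1$.

The specialised equations have height at most $\eta_\nu$, where $\eta_\nu\ge1$ and $\lim\eta_\nu/\theta_\nu=0$. For almost all $\nu$, the functions $t$ are local coordinates on $Z_\nu$ at $x_\nu$, and neither $f$ nor $\partial\Pi_f/\partial f$ vanishes there. Moreover:

> **(G)** For every $c$ there is $\gamma>0$ such that, for almost all $\nu$, no nonzero polynomial of degree at most $c$ and height at most $\gamma\theta_\nu$ vanishes at $t(x_\nu)$.

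Otherwise $t(x)$ would be algebraically dependent over $F$.

Fix $0<\delta<1$. Let $c_1$ be the constant of the product theorem for $\delta/c_2$, where $c_2=O(1)$ is the degree constant of Step 4. Take $\gamma$ from (G) with $c=c_1$. Take $0<\eta<\delta$ sufficiently small in terms of $\gamma/c_1$.

The vectors $\pi x_\nu/\sqrt{\theta_\nu}$ and $r_j(x_\nu)/\theta_\nu$ are bounded in finite-dimensional real spaces, so they have limits. Choose $\nu_1,\dots,\nu_m$ satisfying all the conditions above, and such that:

- these vectors, and the quotient defining $\mu$, are within $\delta$ of their limits;
- $\eta_{\nu_i}\le\eta\theta_{\nu_i}$ and $\theta_{\nu_{i+1}}\ge2c_1\theta_{\nu_i}$.

For large $U$, choose $a_i$ with $U\le d_i\theta_{\nu_i}\le(1+\delta)U$. Then $d_i/d_{i+1}\ge c_1$ and $\sum d_i\eta_{\nu_i}=O(\eta U)$. At $\xi=(x_{\nu_1},\dots,x_{\nu_m})$, formula (1) gives
$$h(\sigma(\xi))-h(\tau(\xi))=U\big(m\mu+O(\delta)\big).\tag{2}$$
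Now let $N$ be large in terms of all these choices.

**Step 3: a small section.** Let $V_N$ be the span, in the function field of $\prod Z_{\nu_i}$, of the monomials of degree $N$ in $\sigma$. Fix a basis consisting of such monomials. The images of the $Z_\nu$ under $\mathcal F$ have bounded degree, so $\dim V_N=O(N^M\prod d_i^n)$.

Let $\mathcal E$ be the space of tuples $(\Phi_r)$ of elements of $V_N$ that are proportional to $(\tau_r^N)$. A section $s$ of $N\mathcal N$ gives a tuple $(s\tau_r^N)$ of sections of $\sigma^*\mathcal O(N)$. Since $\sigma$ is birational onto its image, $V_N$ has codimension $o(N^M)$ in $H^0(\sigma^*\mathcal O(N))$. Therefore
$$\dim\mathcal E\ge\frac{\kappa}{2\,M!}N^M\prod d_i^n.$$

The space $\mathcal E$ is defined over a number field independent of $N$. It is cut out by the equations
$$\Phi_r(y)\tau_{r'}(y)^N=\Phi_{r'}(y)\tau_r(y)^N,$$
with $y$ running through any Zariski dense set. Take those $y$ for which the $t(y_i)$ consist of roots of unity, avoiding the zeros and poles of the $f$ and the zeros of the leading coefficients of the $\Pi_f$.

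For these points $h(f(y_i))=O(\eta_{\nu_i})$. Using the parallelogram law for $a_i\pi y_i+a_{i+1}\pi y_{i+1}$, we get $h(\sigma(y))+h(\tau(y))=O(\eta U)$. So every equation has height $O(\eta NU)$. The number of unknowns is $O(\dim\mathcal E)$. Siegel's lemma gives a nonzero $(\Phi_r)\in\mathcal E$ whose coefficient vector has height $O(\eta NU)$.

**Step 4: its index is small.** Expand at $\xi$ in the variables $t(z_i)-t(x_{\nu_i})$. Give the exponent $\alpha=(\alpha_1,\dots,\alpha_m)$ the weight $\sum|\alpha_i|/(Nd_i)$. Represent $\tau$ by functions regular at $\xi$ and not all zero there. Then $\Phi_r=\Psi\tau_r^N$ for a nonzero power series $\Psi$.

We claim that $\Psi$ has a nonzero coefficient of weight at most $\delta$. Suppose not, and choose $r$ with $\Phi_r\neq0$.

Let $\psi_i$ be the product of the leading coefficients of the $\Pi_f$ on the $i$-th factor. Each $\psi_if(z_i)$ is integral over $\overline{\mathbb Q}[t(z_i)]$. Multiplying $\Phi_r$ by suitable powers $\psi_i^{O(Nd_i)}$ gives a polynomial $\Phi'$ in the $\psi_i$ and the $\psi_if(z_i)$, with the same coefficients.

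Let $\Theta$ be the norm of $\Phi'$ to $\overline{\mathbb Q}(t(z_1),\dots,t(z_m))$. This extension has degree $O(1)$, and $\Theta$ is a nonzero polynomial. By Cayley–Hamilton, $\Phi'$ divides $\Theta$ in the power series ring. So all coefficients of $\Theta$ of weight at most $\delta$ vanish.

Bound the conjugates of $\psi_if(z_i)$ by the coefficients of their monic equations. They grow at most like $(1+|t(z_i)|)^{O(1)}$. So $\Theta$ has degree at most $e_i=c_2Nd_i$ in block $i$, for an integer $c_2=O(1)$. On the $w$-adic unit polydisc, they and $\psi_i$ are bounded by numbers $B_{w,i}\ge1$ with $\sum_w\log B_{w,i}=O(\eta_{\nu_i})$. Cauchy's inequalities then give $h(\Theta)=O(\eta NU)$.

The product theorem now yields a nonzero polynomial of degree at most $c_1$, vanishing at some $t(x_{\nu_i})$, of height $O(c_1\eta U/d_i)=O(c_1\eta\theta_{\nu_i})$. By the choice of $\eta$, this contradicts (G). The claim follows.

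**Step 5: the leading coefficient.** Choose $\alpha$ of least weight with $\Psi_\alpha\ne0$. Then $(\Phi_r)_\alpha=\Psi_\alpha\tau_r(\xi)^N$. So the projective point $((\Phi_r)_\alpha)_r$ has height $Nh(\tau(\xi))$. We bound this height from above.

Fix $i$ and $f$, and put $s=t-t(x_{\nu_i})$ and $y=f/f(x_{\nu_i})-1$. The equation $\Pi_f=0$ can be rewritten as
$$y=\sum_{2|\beta|+l\ge2}b_{\beta l}\,s^\beta y^l,$$
with $O(1)$ terms and coefficients of height $O(\theta_{\nu_i})$. Put $B_w=\max(1,|b_{\beta l}|_w)$.

Induction on $|\beta|$ gives $|y_\beta|_w\le B_w^{2|\beta|-1}$ at finite places. At infinite places there is an extra factor $y^0_\beta$, where $y^0$ is the convergent solution of the same equation with all $b_{\beta l}=1$.

Hence there are radii $\rho_{w,i}\le1$, with $\sum_w\log\rho_{w,i}^{-1}=O(\theta_{\nu_i})$, on whose polydiscs every $f/f(x_{\nu_i})$ is bounded by $1$ at finite places and by $2$ at infinite places. For a monomial $\mathfrak m$ of degree $N$ in $\sigma$, Cauchy's inequality gives
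$$|\mathfrak m_\alpha|_w\le|\mathfrak m(\xi)|_w\prod_i\rho_{w,i}^{-|\alpha_i|},$$
with an extra factor $2^{O(N\sum d_i)}$ at infinite places. Summing over $w$,
$$Nh(\tau(\xi))\le Nh(\sigma(\xi))+O(\eta NU)+O\Big(\sum_i|\alpha_i|\theta_{\nu_i}\Big)\le Nh(\sigma(\xi))+O(\delta NU).$$
With (2), this gives $m\mu\ge-O(\delta)$. Let $\delta\to0$. ∎

## 4. Small loci are cosets

Identify $F$ with $\mathbb C$ over $\overline{\mathbb Q}$. Give the $L_j$ hermitian metrics with translation-invariant curvature. The forms
$$\omega=(d\pi,\ \partial\log\|\chi_1\|^2,\dots,\partial\log\|\chi_k\|^2)$$
identify each tangent space of $G(\mathbb C)$ with $\operatorname{Lie}A\oplus\mathbb C^k$. This is the Heisenberg frame. It is smooth but in general not holomorphic.

**Lemma 5.** *If the small locus $Z$ has dimension $n\ge1$, then $\bigcap_{z\in Z^{\rm sm}}\omega(T_zZ)\ne0$.*

*Proof.* Suppose the intersection is zero. With $m=n+1$, we can choose smooth points $z_1,\dots,z_m$ such that $\bigcap_i\omega(T_{z_i}Z)=0$. This condition is open in the complex topology.

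Put $X=X_{\mathbf 1}(Z,\dots,Z)$, $\Omega=\Omega_{\mathbf 1}$ and $\Delta=\Delta_{\mathbf 1}$. Let $e$ be the dimension of the image of $(\pi_i-\pi_{i+1})_i:X\to A^{m-1}$. Numerically, $\Omega^{e+1}X=0$, and $\Omega^eX$ is a positive multiple of a general fibre $X'$. We may assume that $(z_i)$ is a smooth point of $X'$.

On $X'$ the hermitian bundles $\pi_i^*L_j\otimes\pi_{i+1}^*L_j^{-1}$ are flat. So $u_{ij}=\chi_j(z_i)/\chi_j(z_{i+1})$ is locally a holomorphic map to $\mathbb P^1$, well defined up to rotation. The class $\Delta|_{X'}$ is represented by the semipositive form $2\sum u_{ij}^*\omega_{\rm FS}$.

A tangent vector $(v_i)$ in the kernel of this form has all $\omega(v_i)$ equal. Hence the form is positive at $(z_i)$, and $\Omega^e\Delta^{M-e}X>0$.

Put $P=\Delta_{\mathbf a}+C\Omega_{\mathbf a}+\epsilon H_{\mathbf a}$. By (H), on $X_{\mathbf a}(Z_{\nu_1},\dots,Z_{\nu_m})$ the number
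$$\big(P^M-2M\epsilon P^{M-1}H_{\mathbf a}\big)\Big/\prod d_i^n$$
is a fixed polynomial in $C$ and $\epsilon$, of degree at most $e$ in $C$. The coefficient of $C^e$ is $\binom Me\Omega^e\Delta^{M-e}X+O(\epsilon)$.

Choose $\epsilon=1/R$ so that this coefficient is positive. Then choose $C$ so that the polynomial is positive and $P$ is nef (Lemma 2). Siu's inequality verifies the hypothesis of Proposition 4 for
$$R(P-2\epsilon H_{\mathbf a})=R\Delta_{\mathbf a}+RC\Omega_{\mathbf a}-H_{\mathbf a}.$$
Thus $\lim h(x_\nu)/\theta_\nu=0$, contradicting $n\ge1$. ∎

Abelian subvarieties of $A_F$ and closed subgroups of $T_F$ are defined over $\overline{\mathbb Q}$. Call $x$ *transverse* if $\pi(x)$ lies in no $\overline{\mathbb Q}$-translate of a proper abelian subvariety.

**Lemma 6.** *Suppose $x$ is transverse and $G$ has a section over $\pi(x)+B$, for an abelian subvariety $B$. Then $G$ is the pull-back of a torus bundle $G'$ on $A/B$. The fibres of $q:G\to G'$ are exactly the sections over translates of $B$.*

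*Proof.* The set of $a\in A$ for which all $L_j|_{a+B}$ are trivial is a fibre, over a $\overline{\mathbb Q}$-point, of a homomorphism $A\to(B^\vee)^k$. It contains $\pi(x)$, so it is all of $A$. By the seesaw principle the $L_j$ descend to $A/B$. Two sections over $a+B$ differ by a constant in $T$, which gives the last assertion. ∎

Finite rank and integrality are preserved by such maps $q$, by quotients by subgroups of $T$, and by restriction to translates of abelian subvarieties.

For abelian varieties, the next statement is closely related to von Buhren's height bound [vB].

**Proposition 7.** *Every small locus $Z$ is a coset.*

*Proof.* Induct on $\dim G$. We may assume that $x$ is transverse and $\dim Z\ge1$. After dividing by $T_Z$, we may also assume $T_Z=1$. If $k\ge1$, induction applied to $\pi(x)$ shows that $Z$ dominates a translate $b+B$ of an abelian subvariety. If $k=0$, put $b+B=A$.

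By Lemma 5, there is a nonzero $v=(v_0,v_1,\dots,v_k)$ such that the vector field $\zeta=\omega^{-1}(v)$ is tangent to $Z^{\rm sm}$. In particular $v_0\in\operatorname{Lie}B$. In local coordinates with $\|\chi_j\|^2=|u_j|^2e^{-\varphi_j(z)}$,
$$\zeta=v_0\cdot\partial_z+\sum_j\big(v_j+\partial\varphi_j(v_0)\big)u_j\partial_{u_j}.$$

The tangent bundle of $Z^{\rm sm}$ is a holomorphic subbundle, so antiholomorphic derivatives of $\zeta$ along $Z$ remain tangent to $Z$. The map $Z\to b+B$ is generically submersive if $k\geq1$. Hence, for every $y\in\operatorname{Lie}B$, the field
$$\sum_j\partial\bar\partial\varphi_j(v_0,\bar y)\,u_j\partial_{u_j}$$
is tangent to $Z$. Its coefficients are constant, so it lies in $\operatorname{Lie}T_Z=0$. Therefore $\zeta$ is a holomorphic $T$-invariant vector field on $G|_{b+B}$.

Such fields form the Lie algebra of the theta group, the algebraic group of $T$-equivariant automorphisms of $G|_{b+B}$ covering translations. So the stabiliser of $Z$ in this group has positive dimension. It injects into $B$, because $T_Z=1$. Its identity component is thus a nonzero abelian subvariety $B_1$, whose orbits are sections over translates of $B_1$.

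Lemma 6 for $B_1$ gives $q:G\to G'$ with $Z=q^{-1}(q(Z))$. The variety $q(Z)$ is the small locus of $q(x)$, so it is a coset by induction. Hence $Z$ is a coset. ∎

**Proof of Theorem B.** Let $V\subset G$ be irreducible and closed, of positive dimension, with dense integral points. We show that $V$ is a coset by induction on $\dim G$. We may assume that $T_V=1$ and that $\pi(V)$ lies in no translate of a proper abelian subvariety.

Choose integral points $x_\nu\in V$ that eventually leave every proper closed subset of $V$. By Northcott's theorem, $\theta_\nu=h(x_\nu)\to\infty$. So the small locus $Z\subset V_F$ is a coset of positive dimension.

Since $x$ is generic in $V$ over $\overline{\mathbb Q}$, we have $T_Z\subset T_V=1$. Thus $Z$ is a section over $\pi(x)+B$ with $B\ne0$. Take $q$ from Lemma 6. Its fibre through the generic point of $V$ lies in $V$, so $V=q^{-1}(q(V))$. Apply the induction hypothesis to $q(V)$. ∎

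## 5. Proof of Theorem A

Suppose the theorem fails. Then there are $x_\nu\in\Lambda\setminus Y$, eventually leaving every proper closed subset of $G$, with $h_Y(x_\nu)>\varepsilon h(x_\nu)+\nu$. Since $h_Y=O(h+1)$ off $Y$, we have $\theta_\nu:=h(x_\nu)\to\infty$. We shall show that $\lim h_Y(x_\nu)/\theta_\nu\le0$, which is a contradiction.

**Step 1: set-up.** The small locus $Z$ is a coset of dimension $n\ge1$, lying over some $b+B$. Lemma 6, applied to $G/T_Z$, gives a smooth map $q:G\to G'$ with $Z=q^{-1}(q(x))$. Thus $Z_\nu=q^{-1}(q(x_\nu))$ for almost all $\nu$.

Refine $\bar G$ so that $q$ extends to a morphism $\bar G\to\bar G'$ of toric compactifications. Replace $Y$ by its preimage, which still satisfies the hypothesis.

Take $H$ so ample that $\mathcal I_Y\otimes H$ is globally generated. Two general sections $s_0,s_1$ of this sheaf cut out a scheme $Y'\supset Y$ that meets every stratum in codimension at least two. Off $Y'$,
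$$h_Y\le h_{Y'}+O(1)=h_H-h(s_0:s_1)+O(1).\tag{3}$$

The point $q(x)$ is generic in $G'$ over $\overline{\mathbb Q}$. So, for almost all $\nu$, the fibre of $\bar G\to\bar G'$ over $q(x_\nu)$ has toric dimension at most $n$, and its intersection with $Y'$ has toric dimension at most $n-2$.

The map $W_{\mathbf a}\to\bar G'^m$ is smooth over $G'^m$. Indeed, a dominant toric morphism from a smooth toric variety is smooth over the open torus, and $G/T_Z\to G'$ is smooth. It follows that $X_{\mathbf a}=X_{\mathbf a}(Z_{\nu_1},\dots,Z_{\nu_m})$ is a smooth fibre of this map.

Let $Y_i\subset X_{\mathbf a}$ be the pull-back of $Y'$ from the $i$-th factor, with ideal $\mathcal I_i$. By the bounds on toric dimension, any $r$ of the $Y_i$ meet in codimension at least $2r$. So their equations locally form regular sequences. Consequently
$$\bigcap_i\mathcal I_i^{k_i}=\prod_i\mathcal I_i^{k_i},\qquad
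\mathcal I_i^{\,l}/\mathcal I_i^{\,l+1}\cong\mathcal O_{Y_i}(-lH_i)^{\oplus(l+1)}.\tag{4}$$

**Step 2: counting conditions.** Fix an integer $\ell\ge1$ and take $m>\ell^2n^2$. Put $P=R\Delta_{\mathbf a}+C\Omega_{\mathbf a}+H_{\mathbf a}$. By Lemma 2, it is nef when $C$ is large in terms of $R$.

Put $k_i=N\ell d_i$. By (4), and because $H_i$ is globally generated, requiring a section of $NP$ to lie in $\mathcal I_i^{k_i}$ imposes at most
$$\frac{k_i(k_i+1)}2\,h^0(Y_i,NP)=\frac{\ell^2\,P^{M-2}(d_iH_i)^2}{2\,(M-2)!}N^M+o(N^M)$$
conditions. Here we used asymptotic Riemann–Roch for nef divisors [La, §1.4].

On a modification resolving the maps $(s_0:s_1)$, let $E_i=H_i-\operatorname{pr}_i^*(s_0:s_1)^*\mathcal O(1)$ be the divisor cut out by $\mathcal I_i$. Subtracting the conditions for all $i$ gives
$$\operatorname{vol}\Big(P-\ell\sum_i d_iE_i\Big)\ge P^M-\ell^2\binom M2\sum_iP^{M-2}(d_iH_i)^2.\tag{5}$$
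By (H), the right side is $\prod d_i^n$ times its value on $X=X_{\mathbf 1}(Z,\dots,Z)$.

**Step 3: the leading term.** Put $e=(m-1)\dim B$ and $e'=(m-1)\dim T_Z$, so that $e+e'=M-n$.

Locally over $b+B$ in the complex topology, the pair $(G,Z)$ is a product with $(T,T_Z)$. So $X\to(b+B)^m$ is a fibre bundle. Hence $\Omega^{e+1}X=0$, and $\Omega^eX$ is numerically a positive multiple of the locus $X_0$ where all $\pi_i$ agree. This locus is the closure of
$$\{(t_1z,\dots,t_mz):z\in Z,\ t_i\in T_Z\}.$$

On $X_0$, the coordinates of the $t_i/t_{i+1}$ define a morphism to $(\mathbb P^1)^{k(m-1)}$. Its image has dimension $e'$, and $\Delta$ is the pull-back of $\mathcal O(2,\dots,2)$. So $\Delta^{e'+1}X_0=0$, and $\Delta^{e'}X_0$ is a positive combination of closures of sets $\{(t_1z,\dots,t_mz):z\in Z\}$ with the $t_i$ fixed.

On each such closure, every $H_i$ is numerically the pull-back of $H|_{\bar Z}$. Therefore
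$$\Omega^e\Delta^{e'}H_{i_1}\cdots H_{i_n}X=\kappa_0>0,$$
independently of $i_1,\dots,i_n$.

The right side of (5), evaluated on $X$, thus has degree at most $e$ in $C$. Its coefficient of $C^e$ has degree at most $e'$ in $R$. The coefficient of $C^eR^{e'}$ is
$$\frac{M!\,\kappa_0\,m^n}{e!\,e'!\,n!}\left(1-\frac{\ell^2n(n-1)}{2m}\right)>0.$$
Choose $R$ large and then $C$ large. The volume in (5) is then at least $\kappa\prod d_i^n$, with $\kappa>0$ independent of $\mathbf a$ and the $\nu_i$.

**Step 4: conclusion.** Apply Proposition 4 with $p^+$ given by $H+\ell(s_0:s_1)^*\mathcal O(1)$ and $p^-$ given by $\ell H$. Together with (3), it yields
$$\lim\frac{h_Y(x_\nu)}{\theta_\nu}\le\frac1\ell\lim\frac{h_H(x_\nu)}{\theta_\nu}.$$
The last limit is finite and $\ell$ is arbitrary. ∎

## 6. Proofs of the corollaries

**Corollary C.** We may enlarge $K$. Rational maps from smooth varieties to abelian varieties are morphisms, so there is a birational morphism $\varphi:X\to A$.

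The ramification divisor represents $K_X$. It is contained in $\varphi^{-1}(Y)$ for some closed subscheme $Y\subset A$ of codimension at least two. So $h_{K_X}\le h_Y\circ\varphi+O(1)$ on a dense open set, and Theorem A applies to $\Lambda=A(K)$.

Also $D\le\varphi^*D'$ for some effective divisor $D'$ on $A$. Faltings [F1, Thm. 2] proved that $\lambda_{D',v}\le\varepsilon h+O(1)$ on $A(K)\setminus D'$ for each place $v$. Since $h\circ\varphi=O(h+1)$, adding these bounds and rescaling $\varepsilon$ gives the result. ∎

**Corollary D.** Part (i) is Theorem A for $Y=\{(0,0)\}\subset E_1\times E_2$.

For (ii), Theorem B places the exceptional pairs in finitely many translates of elliptic curves. Two pairs $(mP,nQ)$ on one translate cannot differ in both $m$ and $n$, by the density hypothesis. So one of $m,n$ is constant on each translate, and the gcd is bounded there.

Part (iii) follows in the same way from $Y=\{(0,1)\}\subset E_1\times\mathbb P^1$. On every proper coset of $E_1\times\mathbb G_m$, one coordinate is constant.

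For (iv), Siegel's theorem gives $2\log\operatorname{den}P\sim h(x(P))$. So by (i) the pairs are not Zariski dense. By Theorem B, each curve $\Gamma$ in their closure is a translate of an elliptic curve. Its projections $f_i:\Gamma\to E_i$ are nonconstant, again by Siegel's theorem.

If some point lay in exactly one of $f_1^{-1}(0)$ and $f_2^{-1}(0)$, the infinitely many pairs on $\Gamma$ would be $S$-integral with respect to it, for a finite set $S$. This contradicts Siegel's theorem, so the two fibres coincide.

Choose the origin of $\Gamma$ in this common fibre. Then $f_1,f_2$ are isogenies with the same kernel. That kernel is trivial, because $\Gamma\subset E_1\times E_2$. So $\Gamma$ is the graph of an isomorphism. It is defined over $\mathbb Q$, since it has infinitely many rational points. ∎
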